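\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\EXP{\mathbb E}
\def\PROB{\mathbb P}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\bd{\mathbf d}
\def\bw{\mathbf w}
\def\sP{\mathsf P}
\def\eps{\varepsilon}
\def\lb{\lambda}
\def\Int{\mathop{\rm Int}}
\def\Leb{{\rm Leb}}

\title{Limit shapes for periodic stochastic dispersion in any dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A bounded set is transported by a periodic incompressible stochastic
flow in $\R^n$, $n\ge2$. We prove that if its Hausdorff and box
dimensions both equal $\alpha>0$, then its image at time $t$, divided
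by $t$, converges almost surely to a non random convex body which
depends on the set only through $\alpha$. The body is the same for all
$\alpha\ge n-1$. For $n=2$ this gives the theorem of Dolgopyat, Kaloshin
and Koralov under fewer assumptions. The universality found in the
plane fails for large $n$: a segment can spread more slowly than a ball.
\end{abstract}
\maketitle

\section{Introduction.}

A random incompressible flow spreads a patch of tracer on two scales.
The bulk of the patch diffuses \cite{DKK1}, while its fastest particles
travel a distance proportional to the time \cite{CSS1,CSS2,SS}. Our
subject is the region reached by these fast particles.

Let $\phi_{s,t}$ be the flow on $\R^n$, $n\ge 2$, of the equation
\[
dx_t=\sum_{k=1}^d X_k(x_t)\circ d\theta_k(t)+X_0(x_t)\,dt ,
\]
with independent Brownian motions $\theta_k$ and smooth, divergence free,
$\Z^n$-periodic fields $X_k$. Write $\phi_t=\phi_{0,t}$ and
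$b=\int_{\T^n}X_0$. For a bounded set $\Omega$ put
\[
\Omega_t=\phi_t(\Omega),\qquad \cW_t=\bigcup_{s\le t}\Omega_s,
\]
and let $\cW_t^r$ be the open $r$-neighborhood of $\cW_t$.

Dolgopyat, Kaloshin and Koralov \cite{DKK2} proved that for $n=2$ the
set $\cW_t/t$ has a convex limit shape, common to all $\Omega$ which
contain a curve. Besides the bracket conditions (A)--(C) of Section
\ref{asm}, they assumed zero drift and a Morse condition on the stream
functions. Van Bargen \cite{vB} obtained a version in probability for
isotropic Brownian flows, and Biskamp \cite{Bi} described the rescaled
trajectories of those flows. These results are planar. For general $n$,
Scheutzow \cite{Sch} bounded the speed of $\Omega_t$ from above in terms
of the box dimension of $\Omega$. We know of no earlier shape theorem for
these flows with $n\ge3$.

The following theorem covers every $n$ and initial sets of every
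positive dimension. We write $\dim_H$ and $\overline{\dim}_B$ for the
Hausdorff and upper box dimensions.

\begin{theorem}\label{t1}
Assume {\rm(A)--(C)}. There are non random compact convex sets
$\cK_\alpha$, $0<\alpha\le n$, which are nondecreasing in $\alpha$,
contain $b$ in their interiors, and coincide for $\alpha\ge n-1$, with
the following properties. Let $\cB_\alpha$ be the convex hull of
$\cK_\alpha\cup\{0\}$, let $\Omega$ be bounded, and let $\eps,r>0$.
Almost surely, for all large $t$:

{\rm(a)} If $\overline{\dim}_B\Omega\le\alpha$, then $\Omega_t/t$ lies in
the $\eps$-neighborhood of $\cK_\alpha$.

{\rm(b)} If $\dim_H\Omega\ge\alpha$, then $\cK_\alpha$ lies in the
$\eps$-neighborhood of $\Omega_t/t$. Moreover $t\cC\subset\cW_t^r$ for
any given compact $\cC\subset\Int\cB_\alpha$.

{\rm(c)} If $n=2$ and $\Omega$ contains a compact connected set other
than a point, then $t\cC\subset\cW_t$ for any given compact
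$\cC\subset\Int\cB_2$.
\end{theorem}

Thus $\Omega_t/t\to\cK_\alpha$ and $\cW_t/t\to\cB_\alpha$ in the Hausdorff
metric whenever both dimensions of $\Omega$ equal $\alpha$, for instance
for compact smooth submanifolds. The same holds with $\alpha=n$ whenever
$\dim_H\Omega\ge n-1$. If $b=0$, then in both cases
\[
(1-\eps)t\cB_\alpha\subset\cW^r_t\subset(1+\eps)t\cB_\alpha
\]
for large $t$, and by (c) we recover the theorem of \cite{DKK2} without
the Morse condition. The neighborhood cannot be dropped in general.
Indeed, the H\"older continuity of the flow gives
$\dim_H\cW_t\le\overline{\dim}_B\Omega+2$.

The dependence on $\alpha$ is real, and so is the need for a
hypothesis on dimension.

\begin{theorem}\label{t2}
{\rm(a)} Under {\rm(A)--(C)}, $\cK_\alpha\subset B(b,C\sqrt\alpha)$ with
$C$ independent of $\alpha$.

{\rm(b)} For each $n\ge8$ there is a $2\pi$-periodic flow satisfying
{\rm(A)--(C)}, with $X_0=0$ and all $X_k$ of mean zero, such that
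\[
\max_{v\in\cK_1}|v|\le\sqrt2,\qquad \max_{v\in\cK_n}|v|\ge\sqrt n/128 .
\]

{\rm(c)} For this flow and large $n$, there is a continuous curve
$\Omega$ for which $\cW_t/t$ almost surely has no limit.
\end{theorem}

We obtain no rate of convergence, and we do not know whether
$\cK_1\ne\cK_3$ can occur for $n=3$.

The proof in \cite{DKK2} traps one curve inside a contour built from
another, which is special to the plane. Here we sort orbit segments by
velocity and Lyapunov spectrum, and we determine which sequences of
segments a set of dimension $\alpha$ can follow. The answer is the
variational formula \eqref{defK} for $\cK_\alpha$. In Section \ref{lb} we
realize the permitted sequences by a second moment argument. In Section
\ref{geo} we prove convexity, and in Section \ref{ub} we exclude all
other sequences by a first moment argument. Theorem \ref{t2} is proved in
Section \ref{ex}.

\section{Nondegeneracy assumptions.}\label{asm}

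Let $\mathfrak g$ be the Lie algebra generated by $X_1,\dots,X_d$. We
impose the first three conditions of \cite{DKK2}.

(A) The vectors $X(x)$, $X\in\mathfrak g$, span $\R^n$ for every $x$.

(B) The vectors $(X(x),X(x'))$, $X\in\mathfrak g$, span $\R^{2n}$ whenever
$x-x'\notin\Z^n$.

(C) The fields induced by $\mathfrak g$ on the unit tangent bundle
$\R^n\times S^{n-1}$ span each of its tangent spaces.

We write $\bd$ for the distance on $\T^n$ and $|E|$ for the volume of
$E$. Constants $C,c>0$ may depend on the fields and on fixed exponents
such as $\alpha$, but not on the small parameters $\eps,\delta,\eta$.
We use the following standard facts.

(F1) ({\it Regularity}, \cite[Ch.~4]{Ku}.) The maps $\phi_{s,t}$ are volume
preserving diffeomorphisms commuting with $\Z^n$. The paths
$\omega_j=(\phi_{j,j+u})_{0\le u\le1}$ are i.i.d., and
\[
\Theta_j=2+\sup_{0\le u\le1}\big(\|\phi_{j,j+u}-{\rm id}\|_{C^2}
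+\|\phi_{j,j+u}^{-1}-{\rm id}\|_{C^2}\big)
\]
has all moments. The map $\phi_t^{-1}$ is distributed as the time $t$
map of the equation with $-X_0$ in place of $X_0$.

(F2) ({\it Hypoellipticity}, \cite{Ho}, \cite[Ch.~5]{BB}.) Suppose that in
an open set $O$ a diffusion $z_t$ has generator
$\frac12\sum_{k\ge1}Y_k^2+Y_0$, where $Y_1,\dots,Y_d$ are bracket
generating. For any starting point, $z_t$ has a smooth density in $O$.
The density is jointly smooth in both points when the starting point is
in $O$. On a compact subset of $O$ the density of $z_1$ is at most
$C\int_0^2\PROB\{z_t\in O\}dt$. This is the local subelliptic estimate for
the forward equation, and $C$ is uniform under $C^\infty$-small
perturbations of the fields.

(F3) ({\it Support}, \cite[\S5.7]{Ku}.) Let $u_k(t)$ be piecewise constant.
On a bounded time interval, with positive probability, $\phi_t$ and its
inverse stay as close as we wish to the flow of $X_0+\sum u_kX_k$ and its
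inverse. Fast controls make $X_0$ negligible. Hence, by Chow's theorem,
the one-point motion and the off-diagonal two-point motion lie in a given
nonempty open set at a given positive time with a probability which is
bounded below, locally uniformly in the starting point.

(F4) ({\it Harris' theorem}, \cite{HM}.) Let a Markov kernel $\sP$ have
invariant law $\pi$, and let $\sP V\le\frac12V+C$ for a function $V\ge c$.
Suppose that on each sublevel set of $V$ the measures $\sP(z,\cdot)$
dominate a common nonzero measure. Then
$\int V\,d|\sP^m(z,\cdot)-\pi|\le Ce^{-cm}V(z)$.

In particular, the density of the one-point motion on $\T^n$ is bounded
at time $1$ and tends to $1$ uniformly and exponentially fast. The It\^o
drift $X_0+\frac12\sum(X_k\cdot\nabla)X_k$ has mean $b$, because the
fields are divergence free. Solving the Poisson equation, we get a smooth
map $h$, with $h(x)-x$ periodic, such that
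\begin{equation}\label{mart}
M_t(x)=h(\phi_tx)-h(x)-bt
\end{equation}
is a martingale whose quadratic variation grows at a bounded rate.

Since $\Theta_j=o(j)$ almost surely, it suffices to prove Theorem
\ref{t1} for integer times. In (a) and (b) we may take $\Omega$ compact.

\section{Lower bound.}\label{lb}

\subsection{Auxiliary estimates for the two-point motion.}
Let $\sP_t$ be the transition kernel of the two-point motion on
$\T^n\times\T^n$ minus the diagonal. It preserves Lebesgue measure. Put
\[
V_p(x,x')=\bd(x,x')^{-p},\qquad I_p(\nu)=\iint V_p\,d\nu\,d\nu .
\]

\begin{lemma}\label{ball}
There is a ball $G\subset\T^n$ such that the fields $(X(x),DX(x)w)$,
$X\in\mathfrak g$, span $\R^{2n}$ for all $x\in\overline G$ and $w\ne0$.
\end{lemma}

\begin{proof}
Consider the Lie algebra
$\mathfrak h_x=\{DX(x):X\in\mathfrak g,\ X(x)=0\}\subset\mathfrak{sl}_n$.
The span in question has dimension $n+\dim\mathfrak h_xw$. By (C), the
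connected group with Lie algebra $\mathfrak h_x$ is transitive on rays.
So $\dim\mathfrak h_xw$ does not depend on $w\neq0$ and equals $n$ or
$n-1$. If it equals $n$ at some $x$, a small ball about $x$ will do.

Otherwise the spans define a flat connection on the principal
$\R_+$-bundle $\R^n\times(\R^n\setminus0)\to\R^n\times S^{n-1}$. Its
holonomy is trivial. For $n\ge3$ this is because the base is simply
connected. For $n=2$, $\mathfrak h_x$ is a proper subalgebra of
$\mathfrak{sl}_2$ with no invariant line, so its orbits are ellipses, and
the circle $\{x\}\times S^1$ lifts to a closed curve.

Hence the flows of $X_1,\dots,X_d$ preserve a smooth function
$N(x,w)>0$, positively homogeneous of degree one in $w$. They then
preserve the infimum of $\int N(\gamma,\dot\gamma)$ over curves from $x$ to
$x'$. By (B) and Chow's theorem this infimum is constant on
$\{x-x'\notin\Z^n\}$. This is impossible, since it is positive there and
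tends to $0$ as $x'\to x$.
\end{proof}

The use of $V_p$ as a Lyapunov function goes back to Baxendale and
Stroock \cite{BS}; see also \cite{DKK1}. We need the full range $p<n$ and
include a proof.

\begin{lemma}\label{mix}
For $0<p<n$ we have
$\int V_p\,d|\sP_t(z,\cdot)-\Leb|\le Ce^{-ct}V_p(z)$. In particular
$\sP_tV_p\le CV_p$ for all $t$. The same holds for the inverse flow.
\end{lemma}

\begin{proof}
The map $\tilde\phi_m$ induced on $\T^n\times S^{n-1}$ has Jacobian
$|D\phi_m(x)w|^{-n}$. So $Uf=|D\phi_1(x)w|^{-n/2}f\circ\tilde\phi_1$ is
unitary on $L^2$. Let $Q=\EXP U$. By (C) and (F2), $\tilde\phi_1(x,w)$ has a
uniformly bounded density. By the Cauchy--Schwarz inequality $Q$ maps
$L^2$ boundedly into $L^\infty$, so it is compact on $L^2$.

Suppose that $\|Q\|=1$, and take $f$ with $\|Qf\|=\|f\|=1$. Then
$\EXP\|Uf-Qf\|^2=0$. Extend $f$ to be homogeneous of degree $-n/2$ in $w$.
For some $(x,w)$, the variable $f(\phi_1x,D\phi_1(x)w)$ is then almost
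surely equal to a nonzero constant. A nonzero level set of $f$ meets each
ray at most once, so it is null. But by Lemma \ref{ball}, (F2) and (F3),
the law of $(\phi_1x,D\phi_1(x)w)$ has a nonzero absolutely continuous
part. Hence $\|Q\|<1$.

Let $a_m(p)$ be the average of $\EXP|D\phi_m(x)w|^{-p}$ over
$\T^n\times S^{n-1}$. It is log-convex in $p$, with $a_m(0)=a_m(n)=1$ and
$a_m(n/2)\le\|Q\|^m$. So $a_m(p)\to0$ for $0<p<n$. For $1<q<n/p$,
H\"older's inequality and the bounded density give
\[
\sup_{x,\,|w|=1}\EXP|D\phi_{m+1}(x)w|^{-p}\le Ca_m(pq)^{1/q}\to0 .
\]
By dominated convergence, for some $m$ we have $\sP_mV_p\le\frac12V_p$
near the diagonal. Also $\sP_tV_p\le CV_p$ for $t\le m$, by (F1).
Therefore $\sP_mV_p\le\frac12V_p+C$. The sublevel sets of $V_p$ are
compact, so (F2) and (F3) supply the minorization needed in (F4).
\end{proof}

For an integer $g\ge3$ let $m=\lfloor g/3\rfloor$. Let $\chi_g(y)$ be the
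indicator of the event that $\phi_jy\in G$ for some integer $j\in(m,2m]$.

\begin{proposition}\label{kernel}
{\rm(a)} The measure $\EXP[\chi_g(y);\,\phi_gy\in dx]$ on $\T^n$ has density
at least $1-Ce^{-cg}$.

{\rm(b)} Let $0<p_-<p_+<n$ and $z=(y,y')$, $y\neq y'$. The measure
$\EXP[\chi_g(y);\,(\phi_gy,\phi_gy')\in dz']$ has density at most
\[
1+Ce^{-cg}\min_{p_-\le p\le p_+}V_p(z)V_{n-p}(z').
\]
\end{proposition}

\begin{proof}
(a) The transition densities over $[0,m]$ and $[2m,g]$ are at least
$1-Ce^{-cm}$. In between, $G$ is missed with probability at most $e^{-cm}$.

(b) The minimum is attained at an endpoint, so we may fix $p$. We first
claim that the density of $\sP_1(z,\cdot)$ at $z'=(x,x')$, with $x\in G$,
is at most $CV_p(z)V_{n-p}(z')$. Let $r=\bd(x,x')$. If $r$ is not small,
this follows from (B) and (F2). If $r$ is small, use the coordinates
$(x,w)\mapsto(x,x+rw)$, $\frac12<|w|<2$. In them the two-point fields are
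\[
\big(X_k(x),\ r^{-1}(X_k(x+rw)-X_k(x))\big),
\]
and they converge in $C^\infty$ to $(X_k(x),DX_k(x)w)$ as $r\to0$. By Lemma
\ref{ball} and (F2), the density is at most
\[
Cr^{-n}\int_0^2\PROB\{\bd(\phi_ty,\phi_ty')\le2r\}\,dt\le Cr^{p-n}V_p(z),
\]
as claimed.

Let $\mathsf R\le\sP_m$ be the kernel over $[m,2m]$ restricted to the event
that the first point visits $G$. Sum over the time of a visit. Use the
claim for the step ending at that time, and use Lemma \ref{mix} before
and after it; densities evolve by the two-point kernel of the inverse
flow. We obtain $\mathsf R(z,dz')\le CmV_p(z)V_{n-p}(z')\,dz'$. Thus, with
$\mu=\sP_m(z,\cdot)$,
\[
\mu\mathsf R\le\Leb\,\sP_m+|\mu-\Leb|\,\mathsf R
\le\big(1+Cme^{-cm}V_p(z)V_{n-p}(z')\big)\,dz' .
\]
The evolution over $[2m,g]$ fixes the density $1$ and takes $V_{n-p}$ to at
most $CV_{n-p}$.
\end{proof}

\subsection{Linear growth.}
Fix $\alpha\in(0,n]$, and put $\alpha_0=\min(\alpha,1)$ and
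$p_*=\alpha_0/4$. For a compact $U\subset\R^n$ and $y\in\R^n$ let
\[
\cV(U,y)=\inf\Big\{|a-y|+\log\big(1+I_{p_*}(\nu)^{1/2}\big)\Big\}.
\]
The infimum is over $a\in\Z^n$ and probability measures $\nu$ on
$U\cap(a+[0,1]^n)$. The function $\cV$ is $1$-Lipschitz in $y$, and
${\rm dist}(y,U)\le\cV(U,y)+\sqrt n$. By Frostman's lemma \cite{Ma},
$\cV(U,y)$ is finite if $\dim_HU\ge\alpha$.

The next lemma adapts to measures the device of following the better of
two particles, used in \cite{CSS1,SS}.

\begin{lemma}\label{chase}
There is $\kappa>0$ such that for all $U,y$ and all integers $s\ge0$
\[
\EXP\, e^{\kappa\cV(\phi_sU,\,y+bs)}\le C+Ce^{\kappa\cV(U,y)-cs}.
\]
\end{lemma}

\begin{proof}
Let $c_0$ be the rate in Lemma \ref{mix} for $p_*$. Take a large integer
$g$, and put $\zeta=e^{-c_0g/8}$ and $H(\nu)=1+\zeta I(\nu)^{1/2}$, where
$I=I_{p_*}$. We may use $\log H(\nu)$ as the second term in the definition
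of $\cV$, since this changes $\cV$ by a bounded amount.

Given $(a,\nu)$, let $e$ be a unit vector pointing from $a$ to $y$. Sample
$x,x'$ from $\nu$, independently of each other and of the flow. Let $x^*$
be the one with the larger value of $e\cdot M_g$; see \eqref{mart}. Let
$a'+[0,1)^n$ be the lattice cube containing $\phi_gx^*$, and let $\nu'$ be
$\mu=(\phi_g)_*\nu$ conditioned on this cube.

Given the flow, a cube $Q$ is chosen with probability at most $2\mu(Q)$.
The expected number of cubes charged by $\mu$ is at most $Cg^n$, by (F1).
Hence
\[
\EXP I(\nu')^{1/2}\le2\,\EXP\sum_QI(\mu|_Q)^{1/2}
\le Cg^{n/2}(\EXP I(\mu))^{1/2}\le Cg^{n/2}\big(1+\zeta^4I(\nu)^{1/2}\big).
\]
For large $g$ this gives $\EXP H(\nu')\le2+\zeta H(\nu)$.

Put $\xi=a'-a-bg=M_g(x^*)+O(1)$. Passing from $(a,\nu,y)$ to
$(a',\nu',y+bg)$ increases the quantity minimized in $\cV$ by at most
\[
\Delta=|a+\xi-y|-|a-y|+\log\big(\zeta+H(\nu')/H(\nu)\big).
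\]
If $I(\nu)>\zeta^{-4}$, then $H(\nu)>1/\zeta$, and Jensen's inequality gives
$\EXP\Delta\le C\sqrt g+\log(4\zeta)\le-1$.

Now let $I(\nu)\le\zeta^{-4}$ and $|a-y|\ge g$. The martingale
$N_t=e\cdot(M_t(x)-M_t(x'))$ has quadratic variation
$\int_0^t q_e(\phi_sx,\phi_sx')ds$, where
\[
q_e(x,x')=\sum_{k\ge1}\big(X_k(e\cdot h)(x)-X_k(e\cdot h)(x')\big)^2 .
\]
If $q_e$ vanished identically, (B) would force the unbounded function
$e\cdot(h(x)-h(x'))$ to be constant. So $\iint q_e\ge c$ for all unit
vectors $e$. Lemma \ref{mix}, used for $s\ge3g/4$, now gives
$\EXP N_g^2\ge cg$. As $\EXP N_g^4\le Cg^2$, we get $\EXP|N_g|\ge c\sqrt g$,
and so $\EXP\,e\cdot\xi\ge\frac12\EXP|N_g|-C\ge c\sqrt g-C$. Since
\[
|a+\xi-y|-|a-y|\le-e\cdot\xi+|\xi|^2/(2g),
\]
we again have $\EXP\Delta\le-1$ for large $g$.

Fix such a $g$. In all cases $\EXP e^{|\Delta|/2}$ is uniformly bounded. So
for small $\kappa$ we have $\EXP e^{\kappa\Delta}\le1-\kappa/2$ in the two
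cases above. In the remaining case $|a-y|+\log H(\nu)$ is bounded. Thus
\[
\EXP\,e^{\kappa\cV(\phi_gU,\,y+bg)}\le(1-\kappa/2)e^{\kappa\cV(U,y)}+C .
\]
Iterate this inequality. A leftover time shorter than $g$ costs a
bounded factor, by the same construction.
\end{proof}

\subsection{Types of orbits and the limit shape.}\label{types}
Regard $\omega=(\omega_j)_{j\ge0}$ as a point of a Polish sequence space,
using the $C^2$ topology on diffeomorphisms. The skew product
$(\omega,x)\mapsto({\rm shift}\ \omega,\phi_1x)$, $x\in\T^n$, is continuous.
Let $\cM$ be the set of its invariant probability measures with marginal
$\PROB$. It is weakly compact, and almost every ergodic component of a
measure in $\cM$ lies in $\cM$.

An ergodic $\mu\in\cM$ has a velocity $v=\int(\phi_1x-x)\,d\mu$ and
Lyapunov exponents $\lb_1\ge\dots\ge\lb_n$ with sum zero. Write
$\tau(\mu)=(v,\lb)$. Let $\cT$ be the closure of the set of these pairs
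in the norm $\max(|v|,\max_i|\lb_i|)$. It is compact by (F1), and we call
its elements {\it types}. We also treat $\lb$ as a diagonal matrix. For
each type fix $k=k(\tau)\in\{1,\dots,n-1\}$ with $\lb_k\ge0\ge\lb_{k+1}$,
and put $\Lambda=\lb_1+\dots+\lb_k$.

A {\it window} is a time interval $[s,s+L]$ with integer ends. For
$0<\delta<1$ let $A(s,L;\tau,\delta)$ be the compact set of $x\in\T^n$ such
that, for some matrix $B$ with $|\det B|=1$,
\begin{equation}\label{reg}
|\phi_{s,s+L}x-x-Lv|\le\delta L,\qquad
\max_{0\le j\le L}\|D\phi_{s,s+j}(x)Be^{-j\lb}\|\le e^{\delta L}.
\end{equation}
The matrices in \eqref{reg} have determinant $\pm1$, so their inverses
have norm at most $e^{n\delta L}$. Suppose that $\mu$ is ergodic and
$|\tau(\mu)-\tau|<\delta$. The theorems of Birkhoff and Oseledets then give
\begin{equation}\label{osel}
x\in A(0,L;\tau,\delta)\ \text{ for all large }L,
\qquad\text{for $\mu$-a.e. }(\omega,x).
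\end{equation}
Here the columns of $B$ form an orthonormal basis with growth rates
$\lb_i$.

Let $J_0(\tau)\in[0,\infty]$ be the infimum of the real numbers $a$ with
the following property: for each $\delta$, with positive probability,
$|A(0,L;\tau,\delta)|\ge e^{-aL}$ for all large $L$. Put
$J=J(\tau)=\min(J_0(\tau),\Lambda)$, and for $\beta\in[0,n]$, $u\in\R$ define
\[
P_\tau(\beta)=\int_0^\beta\lb_{\lceil x\rceil}\,dx-J,\qquad
\cL_\tau(u)=\max_{0\le\beta\le n}\big(P_\tau(\beta)+\beta u\big)
=\sum_i(\lb_i+u)^+-J .
\]
The integral is the expression familiar from the dimension formulas of
Falconer \cite{Fa} and of Ledrappier and Young \cite{LY}. The function
$P_\tau$ is concave and attains its maximum at $k$, with $P_\tau(k)\ge0$.
It is bounded and Lipschitz, uniformly in $\tau$.

A {\it plan} is a step function $\bw:[0,T]\to\cT$, together with a
partition of $[0,T]$ into finitely many intervals, called {\it runs}, on
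which it is constant. Let $\bar v(\bw)$ be the average of its velocity
component. For an interval $Y=[s_1,s_2]\subset[0,T]$ let $\alpha_Y=\alpha$
if $s_1=0$, and $\alpha_Y=n$ otherwise. Define
\begin{align}
R(Y)&=\max\Big\{\int_YP_{\bw(s)}(\beta(s))\,ds:\
\beta:Y\to[0,\alpha_Y]\text{ nonincreasing}\Big\}\label{dual}\\
&=\inf\Big\{\alpha_Ya(s_1)+\int_Y\cL_{\bw(s)}(a'(s))\,ds:\
a\ge0\text{ piecewise linear}\Big\}.\label{primal}
\end{align}
Let us check that these agree. By Jensen's inequality we may take $\beta$
constant and $a$ linear on each run. Let $Y$ meet the runs in pieces of
lengths $\ell_j$ and types $\tau_j$, $1\le j\le N$. Apply the minimax
theorem to
\begin{equation}\label{mm}
\alpha_Ya_0+\sum_{j=1}^N\big(\ell_jP_{\tau_j}(\beta_j)
+\beta_j(a_j-a_{j-1})\big),\qquad \beta_j\in[0,n],\ a_j\ge0 .
\end{equation}
The infimum over $a$ is finite exactly when
$\alpha_Y\ge\beta_1\ge\dots\ge\beta_N$, and the equality follows.

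Since $1\le k\le n-1$, truncation shows that the maximum in \eqref{dual}
is attained by a function with values in $[\alpha_0,n-1]$.

The {\it defect} $D_\alpha(\bw)\ge0$ is the supremum of $-\sum_iR(Y_i)$ over
finite, possibly empty, families of nonoverlapping intervals. It scales
linearly when time is dilated. We define
\begin{equation}\label{defK}
\cK_\alpha=\bigcap_{\eps>0}\overline{\{\bar v(\bw):\
\bw\text{ is a plan on }[0,1],\ D_\alpha(\bw)\le\eps\}} .
\end{equation}
This set is compact and nondecreasing in $\alpha$. By the truncation just
mentioned, it does not depend on $\alpha$ for $\alpha\ge n-1$.

The meaning of \eqref{primal} will appear in Section \ref{ub}. The
particles obeying the plan during $Y$ can be tracked by balls of radius
$e^{-a(s)}$, and the expression in braces bounds the logarithm of the
expected number of balls, up to a small error.

\subsection{Measures on regular orbits.}
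Let $C_0=1+\EXP\log\Theta_0$ and $r_L=e^{-5C_0L}$. Call a window {\it tame}
if
\[
\max_{s-1\le j<s+L}\Theta_j<L\qquad\text{and}\qquad
\prod_{s\le j<s+L}\Theta_j<e^{C_0L}.
\]
In a tame window $\|(D\phi_{s,s+j})^{\pm1}\|\le e^{C_0L}$ and
$\|D^2\phi_{s,s+j}\|\le e^{2C_0L}$ for $j\le L$. So for $F=\phi_{s,s+L}$ the
singular values of $DF$ lie in $[e^{-C_0L},e^{C_0L}]$, and
\begin{equation}\label{lin}
|F(x+u)-F(x)-DF(x)u|\le\tfrac12e^{-C_0L}|u|\qquad\text{for }|u|\le r_L .
\end{equation}
The same bounds show that, if $\delta L\ge2$,
\begin{equation}\label{nbhd}
\text{the $r_L$-neighborhood of $A(s,L;\tau,\delta)$ lies in
$A(s,L;\tau,2\delta)$.}
\end{equation}

Call a window $(\tau,\delta)$-{\it good} if it is tame, the set
$A=A(s,L;\tau,\delta)$ is not empty, and
$\max(|A|,e^{-\Lambda L})\ge e^{-(J+\delta)L}$.

\begin{lemma}\label{avail}
Fix $\tau$, $\delta$ and $K>1$. Almost surely, for all large $L$, every
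window $[s,s+L]$ with $L/K\le s\le KL$ is $(\tau,\delta)$-good.
\end{lemma}

\begin{proof}
Tameness follows from the law of large numbers. By \eqref{osel} and the
definition of $J$, there is $L_0$ such that, with positive probability,
the other two conditions hold with $\delta/2$ for all windows $[0,L]$,
$L\ge L_0$. Let $s_0\le s$ be the last time at which the shifted noise has
this property. The ergodic theorem gives $s-s_0=o(s)$, and so
$\sum_{s_0\le j<s}\Theta_j=o(L)$. Therefore, for large $L$, the volume
preserving map $\phi_{s_0,s}$ takes $A(s_0,L+s-s_0;\tau,\delta/2)$ into
$A(s,L;\tau,\delta)$, with $B$ replaced by
$D\phi_{s_0,s}Be^{-(s-s_0)\lb}$.
\end{proof}

For a pair $z=(x,x')$ write $Fz=(Fx,Fx')$ and $\bd(z)=\bd(x,x')$.

\begin{lemma}\label{block}
Let $\delta,\eta>0$, and let $L$ be large in terms of them. For each
$(\tau,\delta)$-good window there is a probability measure $\pi$ on $\T^n$,
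with bounded density, on whose support $|Fx-x-Lv|\le2\delta L$, and with
the following properties for $p,q\in[\alpha_0/2,n-1]$.

{\rm(i)} The $\pi^{\otimes2}$-integral of each of the functions
\[
V_{n-p}(z),\qquad V_q(Fz),\qquad 1_{\{\bd(z)>r_L\}}V_{n-p}(z)V_q(Fz)
\]
is at most $\exp\big(CL(\delta+|p-k|+|q-k|)\big)$.

{\rm(ii)} If $q\le p-\eta$, then
\[
\int_{\bd(z)\le r_L}V_{n-p}(z)V_q(Fz)\,d\pi^{\otimes2}
\le e^{-LP_\tau(q)+C\delta L}.
\]
\end{lemma}

\begin{proof}
We use a crude form of Pesin charts. Let $H=e^{n\delta L}$. For $x\in A$ put
$B_j=D\phi_{s,s+j}(x)Be^{-j\lb}$, so that $\|B_j^{\pm1}\|\le H$. In the
volume preserving charts $y\mapsto\phi_{s,s+j}x+B_jy$ the dynamics is
\[
y_{j+1}=e^\lb y_j+g_j(y_j),\qquad g_j(0)=0,\qquad\|Dg_j(y)\|\le LH^3|y| .
\]
For $\rho\le H^{-4}$ let $Q_x(\rho)$ be the set of initial points with
$|y_j|\le\rho$ for $0\le j\le L$. On the ball of radius $\rho$ we have
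$\|Dg_j\|\le L/H=o(1/L)$.

Write $y=(y^+,y^-)\in\R^k\times\R^{n-k}$ and $\Psi(y_0)=(y_L^+,y_0^-)$. The
orbits with a given value of $\Psi$ are the solutions of
\begin{align*}
y_j^-&=e^{j\lb}y_0^-+\sum_{i<j}e^{(j-1-i)\lb}g_i^-(y_i),\\
y_j^+&=e^{(j-L)\lb}y_L^+-\sum_{j\le i<L}e^{(j-1-i)\lb}g_i^+(y_i).
\end{align*}
Each exponential has norm at most $1$ on the subspace where it acts. So on
sequences bounded by $\rho$ the right side is a contraction with constant
$o(1)$. Hence $\Psi$ is injective on $Q_x(\rho)$, and its image lies
between the balls of radii $\rho/2$ and $2\rho$.

The derivative $\partial y_L/\partial y_0$ is a product of $L$ matrices
$e^\lb+o(1/L)$. Its $i$-th exterior power therefore differs from that of
$e^{L\lb}$ by $o(e^{L(\lb_1+\dots+\lb_i)})$. So its singular values are
$(1+o(1))e^{L\lb_i}$. The Jacobian of $\Psi$ is its leading $k\times k$
minor, which is $(1+o(1))e^{\Lambda L}$. Consequently
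$|Q_x(\rho)|\asymp\rho^ne^{-\Lambda L}$, and for any balls
$O,O'\subset\T^n$ of radii $r,r'$
\[
|Q_x(\rho)\cap O\cap F^{-1}O'|\le C(Hr)^{n-k}(Hr')^ke^{-\Lambda L}.
\]

Choose a maximal disjoint family of sets $Q_x(H^{-7})\subset\T^n$,
$x\in A$. Let $E$ be its union, and let $\pi$ be the normalized volume on
$E$. The bound on displacements is clear. If $Q_{x'}(H^{-7})$ meets
$Q_x(H^{-7})$, then the orbits of $x$ and $x'$ stay $2H^{-6}$-close, so
$x'\in Q_x(H^{-4})$. By maximality, $|A|\le CH^{3n}|E|$. Since the family is
not empty and the window is good, $|E|\ge e^{-JL-C\delta L}$. We also have
\begin{equation}\label{far}
\pi(O\cap F^{-1}O')\le e^{C\delta L}r^{n-k}r'^{\,k}.
\end{equation}
Next let $x\in E$, $r\le r_L$, and let $\sigma_i$ be the singular values of
$DF(x)$. They are within a factor $2H^2$ of $e^{L\lb_i}$, so \eqref{lin}
gives
\begin{equation}\label{near}
\begin{split}
\pi\big(B(x,r)\cap F^{-1}B(Fx,r')\big)
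&\le\frac C{|E|}\prod_i\min(r,r'/\sigma_i)\\
&\le e^{-LP_\tau(q)+C\delta L}\,r^{n-q}r'^{\,q}.
\end{split}
\end{equation}

Now split the integrals according to the dyadic sizes $r$ of $\bd(z)$ and
$r'$ of $\bd(Fz)$. For each $r$ there are $O(L)$ possible values of $r'$.
In (ii), \eqref{near} leaves the sum $CL\sum_rr^{p-q}\le CL/\eta$. In the
third integral of (i) we have $r,r'\ge e^{-CL}$, and by \eqref{far} each of
the $O(L^2)$ terms is at most $e^{C\delta L}r^{p-k}r'^{\,k-q}$. The first two
integrals are handled in the same way. For them, distances below
$e^{-C'L}$ contribute $O(1)$ when $C'$ is large, because $\pi$ and
$F_*\pi$ have densities at most $e^{CL}$.
\end{proof}

\subsection{Gluing.}
We now join regular segments by short pieces of independent noise. The
second moment method used here is a dynamical version of the energy method
for intersections of randomly moved sets; cf.\ \cite[Ch.~13]{Ma}.

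\begin{proposition}\label{glue}
If $\Omega$ is compact and $\dim_H\Omega\ge\alpha$, then almost surely
$\cV(\Omega_T,Tv)=o(T)$ as the integer $T\to\infty$, uniformly in
$v\in\cK_\alpha$.
\end{proposition}

\begin{proof}
As $\cV$ is Lipschitz, it suffices to fix a plan $\bw$ on $[0,1]$ with
$D_\alpha(\bw)\le\eps<1$ and to show that almost surely
$\cV(\Omega_T,T\bar v(\bw))\le C\eps T$ for large $T$.

{\it Step 1: windows and gaps.} Let $\bw$ have $N$ runs. Cut them into
pieces, numbered $1,\dots,M$, of lengths $\ell_m\le\eps/N$ and types
$\tau_m$. Let $\Phi_m$ be the defect of the plan formed by the first $m$
pieces, with $\Phi_{-1}=\Phi_0=0$. Call $m\in\{0,\dots,M\}$ {\it special}
if $m=0$ or piece $m$ ends a run. With $c$ from Proposition \ref{kernel}
for $[p_-,p_+]=[\alpha_0/2,n-1]$, put
\[
\gamma_m=c^{-1}\Big(\Phi_m-\Phi_{m-1}+\frac\eps M
+\frac{C_1\eps}N1_{\{m\text{ special}\}}\Big).
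\]
The constant $C_1$ is fixed in Step 3 and does not depend on the plan.
Thus $\sum\gamma_m\le C\eps$.

Let $t=T/(1+\sum\gamma_m)$. Divide $[0,T]$ at integer times into gap $0$,
window $1$, gap $1$, \dots, window $M$, gap $M$, of lengths
$g_m=\gamma_mt+O(1)$ and $L_m=\ell_mt+O(1)$. Take $\delta,\eta$ small in
terms of $\eps$ and $M$. By Lemma \ref{avail}, almost surely each window
$m$ is $(\tau_m,\delta)$-good for large $T$.

Condition on the noise in the windows, and assume that they are good. The
gaps remain independent, and we denote the expectation over them by
$\EXP'$. Let $F_m$ be the map of window $m$, and take $\pi_m$ from Lemma
\ref{block}. By Frostman's lemma there is a probability measure $\pi_0$ on
$\Omega$ with $I_{\alpha-\eta}(\pi_0)<\infty$. Put $F_0={\rm id}$ and
$\pi_{M+1}=\Leb$.

{\it Step 2: moments.} For $x\in\Omega$ let $W(x)$ be the product of the
following factors along the orbit of $x$: the indicator $\chi_{g_m}$ for
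each gap, and the density of $\pi_m$ at the entry point of each window.
Let $Z=\int W\,d\pi_0$. Proposition \ref{kernel} gives
$\EXP'Z\ge\prod_m(1-Ce^{-cg_m})$ and, for $\psi=1$ or $\psi=V_{p_*}$,
\begin{multline}\label{second}
\EXP'\iint W(x)W(x')\,\psi(\phi_Tx,\phi_Tx')\,d\pi_0\,d\pi_0\\
\le\int\psi(z_{M+1})\prod_{m=0}^M(1+\Gamma_m)
\prod_{m=0}^{M+1}d\pi_m^{\otimes2}(z_m),
\end{multline}
where $\Gamma_m=Ce^{-cg_m}\min_pV_p(F_mz_m)V_{n-p}(z_{m+1})$.

Expand the product. Different maximal strings of consecutive factors
$\Gamma_m$ involve disjoint sets of variables, so each term factorizes. Let
$U_{ij}$ be the integral of $\Gamma_i\cdots\Gamma_j$ over
$z_i,\dots,z_{j+1}$, including the factor $\psi$ if $j=M$. We claim that,
for large $T$,
\begin{equation}\label{U}
U_{ij}\le e^{-\eps t/(2M)}\qquad(0\le i\le j\le M).
\end{equation}

{\it Step 3: proof of \eqref{U}.} Call an index $m$ with $i<m\le j$
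{\it tied} if $\bd(z_m)\le r_{L_m}$. Call the other indices in $[i,j+1]$
{\it free}. There are at most $2^M$ patterns of tied indices; fix one.

Two consecutive free indices $l<l'$ bound a {\it link}. It consists of the
gaps $l,\dots,l'-1$ and the tied windows between them. We assign a number
$\beta_m$ to each of its gaps.
\begin{itemize}
\item If the link has no special gap, then the windows $l,\dots,l'$ have a
common type $\tau$. Put $\beta_m=k(\tau)$.
\item Otherwise call the link special, and let $Y\subset[0,1]$ be the union
of the pieces $l+1,\dots,l'-1$. Let
$\beta_{l+1}\ge\dots\ge\beta_{l'-1}$ be the values on these pieces of a
maximizer in \eqref{dual} with range in $[\alpha_0,n-1]$, and put
$\beta_l=\beta_{l+1}$. If $Y$ is empty, put $\beta_l=\alpha_0$ and $R(Y)=0$.
\end{itemize}
In $\Gamma_m$ use the exponent $p_m=\beta_m-(m+1)\eta\ge\alpha_0/2$. The
integral now splits into one factor for each index.

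The index $0$, if present, gives a bounded factor, since
$\beta_0\le\alpha$. The index $M+1$ does too, since $p_M>p_*$. For a tied
window we have $p_m\le p_{m-1}-\eta$, so Lemma \ref{block}(ii) gives the
factor
\[
\exp\big(-L_mP_{\tau_m}(\beta_m)+C(\delta+M\eta)L_m\big).
\]
The sum of $L_mP_{\tau_m}(\beta_m)$ over the tied windows is nonnegative for
an ordinary link, and equals $tR(Y)+O(M)$ for a special one.

By Lemma \ref{block}(i), a free window gives $\exp(C(\delta+M\eta)L_m)$,
times at most $e^{CnL_m}$ for each special link that it bounds. As
$\ell_m\le\eps/N$, we can fix $C_1$ so that these extra factors are at most
$e^{C_1\eps t/N}$ per special link.

The number of special links is at most the number of special gaps among
$i,\dots,j$. The intervals $Y$ do not overlap and lie in the pieces
$i+1,\dots,j$, so $-\sum R(Y)\le\Phi_j-\Phi_i$. By the choice of $\gamma_m$,
the factor $\prod_{m=i}^je^{-cg_m}$ absorbs both of these losses. We are
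left with
\[
U_{ij}\le\exp\big(-\eps t/M+C(\delta+M\eta)t+o(t)\big),
\]
which gives \eqref{U} for small $\delta$ and $\eta$.

{\it Step 4: conclusion.} With $\psi=1$, \eqref{second} and \eqref{U} show
that $\EXP'(Z-1)^2$ is exponentially small. With $\psi=V_{p_*}$ they show
that $\mu=(\phi_T)_*(W\pi_0)$ satisfies $\EXP'I_{p_*}(\mu)\le C$. So outside
an event of conditional probability $O(T^{-2})$, the measure $\mu$ has mass
at least $\frac12$ and energy at most $T^2$.

By the law of large numbers, the sum of $\Theta_j$ over the gaps is almost
surely at most $C\eps T$ for large $T$. Then $\mu$ is carried by
$\Omega_T\cap B(T\bar v(\bw),C\eps T)$. Conditioning $\mu$ on its heaviest
lattice cube gives a probability measure of energy at most $CT^{2n+2}$. The
Borel--Cantelli lemma finishes the proof.
\end{proof}

\subsection{Sweeping.}
\begin{lemma}\label{sweep}
Let $y_0\in\R^n$ and $K,r>0$. There is $q>0$ such that, for every compact
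$U$ with $\cV(U,y_0)\le K$, the set $\phi_1U$ meets $B(y_0,r)$ with
probability at least $q$. If $n=2$ and $U$ is connected, then also
\[
\PROB\Big\{B(y_0,r_0)\subset\bigcup_{s\le2}\phi_sU\Big\}\ge q,
\]
where $r_0>0$ depends only on $y_0$.
\end{lemma}

\begin{proof}
The set $U$ contains two points at bounded distance from $y_0$ whose
distance in $\T^n$ is bounded below. The first claim follows from (F3).

Let $n=2$. We may assume that $w_1=X_1(y_0)\ne0$. Let $\mathcal G$ be the
group generated by the flows of $X_1,\dots,X_d$. Put $g_1={\rm id}$. By (C)
and Chow's theorem, some $g_2\in\mathcal G$ fixes $y_0$ and takes $w_1$ to a
vector $w_2$ transverse to it. By the local form of Chow's theorem, there
are $g_i^\pm\in\mathcal G$ which take $y_0$ to $y_0\pm\rho w_{3-i}$ and tend
to the identity in $C^1$ as $\rho\to0$. The four arcs
\[
u\mapsto g_i^\pm g_ie^{uX_1}y_0=y_0\pm\rho w_{3-i}+uw_i+o(\rho),
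\qquad|u|\le2\rho,\quad i=1,2,
\]
form the pattern $\#$ around $y_0$. Fix a small $\rho$. Any four continuous
arcs uniformly close to these separate a fixed small disc $O$ about $y_0$
from the complement of $B(y_0,1)$.

A control $u_k=-1$ multiplies the inverse of the driftless controlled flow
on the right by the flow of $X_k$. So there is a piecewise constant control
for which this inverse passes through all the maps $g_i^\pm g_ie^{uX_1}$.
Run that control quickly and apply (F3). With positive probability, for
all $y$ in some disc $B(y_0,r_0)$, the curve
$\{\phi_{1,s}^{-1}y:1\le s\le2\}$ contains four such arcs.

Independently, with probability bounded below, $\phi_1$ takes one of our
two points into $O$ and the other outside $B(y_0,1)$. The connected set
$\phi_1U$ then meets each of these curves. This means that $y\in\phi_sU$
for some $s\le2$.
\end{proof}

\begin{proposition}\label{fill}
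Let $\Omega$ be compact, $\dim_H\Omega\ge\alpha$, $r>0$, and let
$\cC\subset\Int\cK_\alpha$ be compact. Almost surely $t\cC\subset\cW_t^r$
for large $t$. If $n=2$ and $\Omega$ is connected, then almost surely
$t\cC\subset\cW_t$ for large $t$.
\end{proposition}

\begin{proof}
Let $\cC'\subset\Int\cK_\alpha$ be a compact neighborhood of $\cC$. Choose
$\sigma>0$ with $(\cC'-\sigma b)/(1-\sigma)\subset\cK_\alpha$, and put
$T=\lfloor(1-\sigma)t\rfloor$. By Proposition \ref{glue},
$\cV(\Omega_T,y-b(t-T))=o(t)$ uniformly in $y\in t\cC'$. Apply Lemma
\ref{chase} on $[T,t]$ at the $O(t^n)$ points of a $1$-net in $t\cC'$. The
Chebyshev inequality and the Borel--Cantelli lemma show that, almost
surely for large integers $t$,
\begin{equation}\label{log}
\cV(\Omega_t,y)\le C_2\log t\qquad\text{for all }y\in t\cC'.
\end{equation}

Cover $\R^n$ by the integer translates of finitely many balls
$B(y_0,r/2)$. For the second claim use the balls $B(y_0,r_0)$ of Lemma
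\ref{sweep} instead. Take a ball of the cover which meets $t\cC$, and call
its center $y$. Let $m=\lceil\log^2t\rceil$, and consider the times
$s=t-m,t-2m,\dots,t-m^2$.

Suppose that $\cV(\Omega_s,y-b(m-2))\le C_2\log t$. By Lemma \ref{chase},
$\cV(\Omega_{s+m-2},y)\le K$ with conditional probability at least
$\frac12$, where $K$ is a constant. By Lemma \ref{sweep}, the ball is then
hit (respectively, swept) by time $s+m$ with probability at least $q$.

So the probability that the supposition holds at all $m$ times and yet all
$m$ attempts fail is at most $(1-q/2)^m$. This is summable over the
$O(t^n)$ balls and over $t$. By \eqref{log}, the supposition does hold at
all these times when $t$ is large.
\end{proof}

\section{Geometry of the limit shapes.}\label{geo}

Two plans of small defect may have a large defect when performed one after
the other. We show that a suitable reordering avoids this.

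\begin{proposition}\label{convex}
The set $\cK_\alpha$ is convex.
\end{proposition}

\begin{proof}
Put $\tilde\cL_\tau(u)=\cL_\tau(u)-\alpha u$. Call a type {\it low} if
$P_\tau<0$ on $[\alpha,n]$. If $\tau$ is not low, then
$\tilde\cL_\tau(u)\ge0$ for all $u\ge0$. If $\tau$ is low, then
$k(\tau)<\alpha$. Hence $u_\tau=-P_\tau'(\alpha-)$ is nonnegative, and
$\tilde\cL_\tau(u_\tau)=P_\tau(\alpha)<0$.

Let $\bw^\circ$ be the plan $\bw$ with its low runs cut out. For an interval
$Y=[s_1,s_2]$ of $\bw^\circ$, let $\tilde R(Y)$ be the maximum \eqref{dual}
under the extra constraint $\beta\ge\alpha$. Adding $-\alpha a_N$ to
\eqref{mm} shows that $\tilde R(Y)$ is the infimum over $a\ge0$ of
\begin{equation}\label{tilde}
(\alpha_Y-\alpha)a(s_1)+\int_Y\tilde\cL_{\bw^\circ(s)}(a'(s))\,ds .
\end{equation}
We claim that for nonoverlapping intervals $Y_i$ of $\bw^\circ$
\begin{equation}\label{strong}
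-\sum_i\tilde R(Y_i)\le D_\alpha(\bw).
\end{equation}

Let $\hat Y$ be the interval of $\bw$ obtained by putting the low runs back
into $Y$, extended back to $0$ if $s_1=0$. Given $a\ge0$ on $Y$, let
$\hat a$ on $\hat Y$ start from $a(s_1)$, have the slopes of $a$ on the
retained runs, and have slope $u_\tau$ on the low ones. Then $\hat a\ge0$.
Put
\[
e(s)=\hat a(s)-\min\{\hat a(s'):s'\in\hat Y,\ s'\ge s\}.
\]
Let $E$ run over the closures of the components of $\{e>0\}$. On each $E$
we have $e'=\hat a'$. The function $e$ vanishes at the ends of $E$, except
possibly at the left end of $\hat Y$, where $e\le a(s_1)$. Using $e$ in
\eqref{primal}, we get
\[
\sum_ER(E)\le(\alpha_Y-\alpha)a(s_1)
+\int_{\{e>0\}}\tilde\cL_{\bw(s)}(\hat a'(s))\,ds .
\]
The integrand is negative on the low runs. On the part of the retained runs
where $e=0$ it is nonnegative, because $\hat a'\ge0$ there. So the right
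side is at most \eqref{tilde}. Summing over $i$ gives \eqref{strong}.

Given plans $\bw_1,\bw_2$ of any durations, form $\bw$ by performing
$\bw_1^\circ$, then $\bw_2^\circ$, and then all the low runs of both in order
of decreasing $k$. An interval of $\bw$ splits into at most three parts. On
the first two use the maximizers for $\tilde R$. On the third use
$\beta=k(\tau)<\alpha$, for which $P_\tau\ge0$.

A maximizer for $\tilde R$ on a part which begins at the start of
$\bw_1^\circ$ or $\bw_2^\circ$ is identically $\alpha$. So the combined
function is allowed in \eqref{dual}, and \eqref{strong} gives
\[
D_\alpha(\bw)\le D_\alpha(\bw_1)+D_\alpha(\bw_2).
\]
Dilating $\bw_1,\bw_2$ to durations $\sigma$ and $1-\sigma$ proves
convexity.
\end{proof}

For $\alpha\ge n-1$ constant plans have no defect. Hence
\[
\cK_n=\Big\{\int(\phi_1x-x)\,d\mu:\ \mu\in\cM\Big\},
\]
which is the rotation set of the random system (cf.\ \cite{FT} for $n=2$).
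In particular, this identifies the shape found in \cite{DKK2}.

\section{Upper bound.}\label{ub}

Throughout this section $\overline{\dim}_B\Omega\le\alpha$, and $\eps>0$ is
small.

\subsection{Itineraries.}
We first cover most of every orbit by segments of known type, using the
tiling argument of Katznelson and Weiss \cite{KW}. By the definition of
$J_0$, each type has a number $\delta_\tau\in(0,\eps)$ such that almost
surely
\begin{equation}\label{small}
|A(s,L;\tau,2\delta_\tau)|<e^{-(J(\tau)-\eps)L}
\end{equation}
holds, for each $s$, for infinitely many $L$. Choose a finite set
$\cT_0\subset\cT$ such that the open balls of radius $\delta_\tau$ about
$\tau\in\cT_0$ cover $\cT$. Let $L_0\ge1/\eps$ be large in terms of $\eps$
and $\cT_0$.

For $\tau\in\cT_0$, call $[s-1,s+L]$ a $\tau$-{\it tile} for a given orbit if
\begin{itemize}
\item $L\ge L_0$, the window $[s,s+L]$ is tame, and \eqref{small} holds;
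\item at time $s$ the orbit is in $A(s,L;\tau,\delta)$ for some
$\delta<\delta_\tau$.
\end{itemize}
These conditions are open in $(\omega,x)$. For \eqref{small} this is because
$A$ has a closed graph, so its volume is upper semicontinuous in $\omega$.

A $\tau$-{\it stretch} is an interval with integer ends, of length $S\ge1$,
which contains nonoverlapping $\tau$-tiles, each of length at most $\eps S$,
of total length at least $(1-\eps)S$.

\begin{lemma}\label{tiling}
Almost surely, for all large $t$, every orbit has nonoverlapping stretches
in $[0,t]$ of total length at least $(1-2\eps)t$.
\end{lemma}

\begin{proof}
Let $\mu\in\cM$ be ergodic, and choose $\tau\in\cT_0$ with
$|\tau(\mu)-\tau|<\delta_\tau$. By \eqref{osel} and \eqref{small}, a
$\tau$-tile starts at time $0$ for $\mu$-almost every $(\omega,x)$. For some
$L_1$, one of length at most $L_1$ does so with $\mu$-probability greater
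than $1-\eps/2$. Apply Birkhoff's theorem and select such tiles greedily
from left to right. We find that, $\mu$-almost surely, $[0,S]$ is a
$\tau$-stretch for all large $S$.

Let $O_m$ be the open set where $[0,S]$ is a stretch for some $S\le m$. By
ergodic decomposition, $\mu(O_m)\uparrow1$ for all $\mu\in\cM$. These
functions of $\mu$ are lower semicontinuous and $\cM$ is compact. So for
some $m$ we have $\mu(O_m)>1-\eps$ on all of $\cM$.

For almost every $\omega$, the empirical measures of its shifts converge to
$\PROB$. For such $\omega$, any $x_i$ and any $t_i\to\infty$, the empirical
measures of the first $t_i$ iterates of $(\omega,x_i)$ are tight, and their
limit points lie in $\cM$. As $O_m$ is open, for large $t$ every orbit
spends at most $\eps t$ steps outside $O_m$. Now select stretches greedily.
\end{proof}

An {\it itinerary} is a list of stretches as in Lemma \ref{tiling},
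together with their types and tiles, regarded as non random data. It is
described by at most $4t/L_0$ times carrying labels from a finite set. So
there are at most $e^{\eps t}$ itineraries if $L_0$ is large.

Extend the stretches of an itinerary, by any fixed rule, to runs which
partition $[0,t]$. This gives a plan $\bw$ with at most $\eps t$ runs. At
most $4\eps t$ unit steps lie outside the windows of the tiles. By the
Cauchy--Schwarz inequality and the law of large numbers for $\Theta_j^2$,
the sum of $\Theta_j$ over any such set of steps is at most
$C\sqrt\eps\,t$ for large $t$. Hence an orbit which follows the itinerary
satisfies
\begin{equation}\label{disp}
|\phi_tx-x-t\bar v(\bw)|\le C\sqrt\eps\,t .
\end{equation}

\subsection{Estimates in probability.}
\begin{proposition}\label{first}
For large $t$, the probability that a given itinerary is followed by some
point of $\Omega$ is at most $\exp(-D_\alpha(\bw)+C\eps t)$.
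\end{proposition}

\begin{proof}
Let $\alpha'=\min(\alpha+\eps,n)$. The set $\Omega$ is covered by
$O(r^{-\alpha'})$ balls of radius $r\le1$. Since $P_\tau$ is uniformly
Lipschitz, $D_\alpha\le D_{\alpha'}+C\eps t$. We therefore work with
$\alpha'$ in the definition of $R$.

Take a family of intervals which attains the defect to within $1$, and
discard those with $R\ge0$. Since $P_\tau(k)\ge0$, no remaining interval
lies within one run unless it contains $0$. So each run overlaps at most
two of them. Shrink them to have integer ends. We get intervals $Y_i$ with
\[
\sum_iR(Y_i)\le-D_\alpha(\bw)+C\eps t .
\]

For $Y=Y_i=[s_1,s_2]$, consider the event that some orbit has all the
prescribed tiles which lie inside $Y$. Here the orbit starts at time $s_1$
from $\Omega$ if $s_1=0$, and from anywhere in $\T^n$ otherwise. These
events are independent for different $i$.

To bound the probability of one of them, we cover the surviving points by
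balls of a common non random radius. The centers are chosen from fine
grids and depend only on the past. The probability is at most the expected
final number of balls. We use three operations.

(1) Changing the radius from $r$ to $r'$ multiplies the number of balls by
at most $C\max(1,r/r')^n$.

(2) A unit time step at constant radius multiplies the expected number by
at most $C\,\EXP\Theta_0^n$.

(3) Crossing a $\tau$-tile $[s-1,s+L]$, from radius $r\le e^{-6C_0L}$ to
radius $re^{-uL}$, multiplies the expected number by at most
$\exp(L\cL_\tau(u)+C\eps L)$.

Only (3) needs proof. Suppose that $B(y,r)$ contains a point for which the
interval is a $\tau$-tile. Then $y'=\phi_{s-1,s}y$ lies in
$A(s,L;\tau,2\delta_\tau)$, by \eqref{nbhd}, and this set satisfies
\eqref{small}. Given the past up to time $s-1$, the point $y'$ has a bounded
density and is independent of the window. So the ball survives with
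probability at most $Ce^{-(J-\eps)L}$. If it survives, then by \eqref{reg}
and \eqref{lin} its image lies in an ellipsoid with semiaxes at most
$re^{\lb_iL+C\eps L}$. This ellipsoid is covered by
$\exp(L\sum_i(\lb_i+u)^++C\eps L)$ balls of radius $re^{-uL}$. This proves
(3).

Choose $a\ge0$, linear on the intersection of $Y$ with each run, which
attains \eqref{primal} to within $1$. Start with $O(e^{\alpha_Ya(s_1)})$
balls of radius $e^{-a(s_1)}$. The implied constant depends on $\eps$ and
$\Omega$ only when $s_1=0$, which happens for at most one interval.

Consider the intersection of $Y$ with a run of type $\tau$. Let it have
length $\ell$, and let $a$ go from $a_-$ to $a_+$ on it. Let $S$ be the
length of the stretch in this run. Let $\ell'$ be the total length of the
windows of the tiles contained in the intersection.

First reduce the radius by the factor $e^{-6C_0\eps S}$. Cross the tiles by
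(3) with $u=(a_+-a_-)/\ell'$, and cross the other steps by (2). At the end
enlarge the radius to $e^{-a_+}$. The radius is always small enough for
(3), because $a_\pm\ge0$ and $L\le\eps S$. If $\ell'=0$, use only (1) and
(2). In either case the logarithm of the total factor is at most
\begin{multline*}
\sum_i(\lb_i\ell'+a_+-a_-)^+-J\ell'+C(\eps S+\ell-\ell'+1)\\
\le\ell\,\cL_\tau\Big(\frac{a_+-a_-}\ell\Big)+C(\eps S+\ell-\ell'+1).
\end{multline*}

Here $\ell-\ell'$ is at most $2\eps S$ plus the number of steps of the run
which lie outside windows. Each run is used at most twice, so the errors
for all the $Y_i$ add up to at most $C\eps t$. The product of the
probabilities is therefore at most $\exp(\sum_iR(Y_i)+C\eps t)$.
\end{proof}

\subsection{Almost sure convergence.}
\begin{proof}[Proof of Theorem \ref{t1}]
Sum the bound of Proposition \ref{first} over the itineraries. For a
suitable constant $C_3$, almost surely for large $t$, no point of $\Omega$
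follows an itinerary with $D_\alpha(\bw)>C_3\eps t$. By Lemma \ref{tiling}
and \eqref{disp}, every point of $\Omega_t/t$ is then within $C\sqrt\eps$ of
the velocity of a plan on $[0,1]$ with defect at most $C_3\eps$. The compact
sets in \eqref{defK} decrease to $\cK_\alpha$ as $\eps\to0$. This proves
(a).

Take a compact $\Omega$ with both dimensions equal to $\alpha$, for example
a product of Cantor sets or a cube. Then $\cV(\Omega,y)\le|y|+C$. By Lemma
\ref{chase}, $\EXP e^{\kappa\cV(\Omega_t,t(b+u))}$ stays bounded for all $u$
in a neighborhood of $0$. By (a), such points $b+u$ lie in $\cK_\alpha$. So
$b\in\Int\cK_\alpha$. The other properties of $\cK_\alpha$ were proved in
Subsection \ref{types} and in Proposition \ref{convex}.

The first claim of (b) follows from Proposition \ref{glue}. By convexity,
$\Int\cB_\alpha=\bigcup_{0<s\le1}s\Int\cK_\alpha$. So a compact subset of
$\Int\cB_\alpha$ is covered by finitely many sets $s_i\cC_i$, with
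$s_i\in(0,1]$ and $\cC_i\subset\Int\cK_\alpha$ compact. Proposition
\ref{fill}, at the times $s_it$, gives the second claim of (b).

For (c), apply the same argument to the connected subset of $\Omega$. Its
Hausdorff dimension is at least $1$, and $\cK_1=\cK_2$ when $n=2$.
\end{proof}

\section{Dependence on the initial set.}\label{ex}

\begin{proof}[Proof of Theorem \ref{t2}]
(a) This is a covering estimate of the kind used in \cite{Sch}. Let both
dimensions of $\Omega$ equal $\alpha$. For large $t$, cover $\Omega$ by
$e^{2\alpha C_0t}$ balls of radius $e^{-C_0t}$. Almost surely, for large
$t$, their images under $\phi_t$ have diameter at most $2$. By \eqref{mart},
each center $x$ satisfies
\[
\PROB\{|\phi_tx-x-bt|>ut+C\}\le Ce^{-cu^2t}.
\]
Take $cu^2=3\alpha C_0$, and use the Borel--Cantelli lemma and Theorem
\ref{t1}(b).

(b) Let $X_0=0$, and take the fields
\[
(n-1)^{-1/2}\cos x_j\ \partial_i,\qquad
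(n-1)^{-1/2}\sin x_j\ \partial_i,\qquad i\ne j .
\]
The period $2\pi$ can be changed to $1$ by rescaling.

In two variables, the Poisson bracket of Fourier modes with nonparallel
frequencies $k,l$ is a nonzero multiple of the mode $k+l$. So for all
$i\ne j$, $\mathfrak g$ contains the Hamiltonian field of every
trigonometric polynomial in $(x_i,x_j)$. Such fields take arbitrary values
at two distinct points of the $(x_i,x_j)$-torus. At one point they have an
arbitrary value and an arbitrary traceless derivative. Fix $j$ with
$x_j\ne x_j'$ (respectively, $w_j\neq0$) and let $i$ vary. This gives (B)
(respectively, (A) and (C)).

The one-point motion is a standard Brownian motion, and It\^o's formula
gives $\EXP|D\phi_t(x)w|^2=e^t|w|^2$. Let $\gamma$ be a unit segment, $\xi$ a
unit vector, and $f_t(x)=\exp(\xi\cdot\phi_tx/\sqrt2)$. Bound
$\max_\gamma f_t$ by its value at an endpoint plus its variation along
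$\gamma$. The Cauchy--Schwarz inequality gives
$\EXP\max_\gamma f_t\le Ce^t$. Hence $\xi\cdot v\le\sqrt2$ on $\cK_1$, which
is the first inequality.

For the second, put $\xi=n^{-1/2}(1,\dots,1)$ and
$N_t(x)=\xi\cdot(\phi_tx-x)$. For two particles let $z=\phi_tx-\phi_tx'$ and
\[
u_i=1-\cos z_i,\qquad u=\frac1n\sum_iu_i,\qquad
a_i=\frac1{n-1}\sum_{j\ne i}u_j .
\]
The $z_i$ are orthogonal martingales whose quadratic variations have rates
$2a_i$. The covariation of $N(x)$ and $N(x')$ has rate $1-u$. We have
$\frac1n\sum a_i=u$ and $\frac1n\sum a_iu_i\le u^2$. So $u$ has drift
$\frac1n\sum a_i(1-u_i)\ge u(1-u)$, and its quadratic variation has rate at
most $4u^2/n$. Thus $\log u$ has bounded drift, which is at least
$1-u-2/n$, and quadratic variation rate at most $4/n$.

Let $p=n/32$ and $\vartheta=\sqrt n/32$. With normalized volume on the
torus, define
\[
Z_t=\int e^{\vartheta N_t(x)}dx,\qquad
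Y_t=\iint u^{-p}e^{\vartheta N_t(x)+\vartheta N_t(x')}dx\,dx' .
\]
Here $Y_0<\infty$ because $2p<n$. Let $\langle\cdot\rangle$ denote the
average with respect to
$Z_t^{-2}e^{\vartheta N_t(x)+\vartheta N_t(x')}dx\,dx'$. As in the overlap
formula for directed polymers, It\^o's formula gives
\[
\EXP\log Z_t=\frac{\vartheta^2}2\int_0^t\EXP\langle u\rangle\,ds\ge0 .
\]
The drift of the integrand of $Y_t$, divided by that integrand, is at most
\[
-p\Big(1-u-\frac2n\Big)+\frac12\Big(2\vartheta+\frac{2p}{\sqrt n}\Big)^2
\le p\Big(u-\frac12\Big),
\]
since $n\ge8$. As $u^{-p}$ is a decreasing function of $u$, we have
$\langle u^{1-p}\rangle\le\langle u\rangle\langle u^{-p}\rangle$. Hence
\[
\EXP\log Y_t\le\log Y_0+p\int_0^t\Big(\EXP\langle u\rangle-\frac12\Big)ds .
\]
On the other hand $Y_t\ge2^{-p}Z_t^2$, so the left side is bounded below. It
follows that $\int_0^t\EXP\langle u\rangle\,ds\ge t/2-C$, and therefore
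\[
\EXP\max_xN_t(x)\ge\vartheta^{-1}\EXP\log Z_t\ge\vartheta t/4-C .
\]
The variables $\max_xN_t(x)/t$ are bounded in $L^2$ by (F1). By Theorem
\ref{t1}, applied to a period cube, they converge to
$\max_{\cK_n}\xi\cdot v$. So this maximum is at least
$\vartheta/4=\sqrt n/128$.

(c) For large $n$, part (b) gives $\cB_1\ne\cB_n$. Nonconstant polygonal
curves are dense in $C([0,1],\R^n)$, and so are curves whose image has an
interior point. Their limit shapes are $\cB_1$ and $\cB_n$ respectively.
For fixed $t$, the set $\cW_t$ depends continuously on the curve.

We can therefore choose nested closed balls in $C([0,1],\R^n)$ with radii
tending to zero, and times $t_i\uparrow\infty$, with the following property.
For each curve in the $i$-th ball, with probability at least $1-2^{-i}$, the
set $\cW_{t_i}/t_i$ is within $1/i$ of $\cB_1$ if $i$ is odd, and of $\cB_n$
if $i$ is even. By the Borel--Cantelli lemma, the curve common to all the
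balls almost surely has no limit shape.
\end{proof}

\begin{thebibliography}{DKK2}

\bibitem[vB]{vB} H. van Bargen, {\it A weak limit shape theorem for planar
isotropic Brownian flows}, arXiv:1006.5851.

\bibitem[BS]{BS} P. Baxendale, D. Stroock, {\it Large deviations and
stochastic flows of diffeomorphisms}, Probab. Theory Related Fields {\bf 80}
(1988), 169--215.

\bibitem[Bi]{Bi} M. Biskamp, {\it Asymptotic support theorem for planar
isotropic Brownian flows}, arXiv:1007.1112.

\bibitem[BB]{BB} M. Bramanti, L. Brandolini, {\it H\"ormander operators},
World Scientific, 2023.

\bibitem[CSS1]{CSS1} M. Cranston, M. Scheutzow, D. Steinsaltz, {\it Linear
expansion of isotropic Brownian flows}, Electron. Comm. Probab. {\bf 4}
(1999), 91--101.

\bibitem[CSS2]{CSS2} M. Cranston, M. Scheutzow, D. Steinsaltz, {\it Linear
bounds for stochastic dispersion}, Ann. Probab. {\bf 28} (2000), 1852--1869.

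\bibitem[DKK1]{DKK1} D. Dolgopyat, V. Kaloshin, L. Koralov, {\it Sample path
properties of the stochastic flows}, Ann. Probab. {\bf 32} (2004), 1--27.

\bibitem[DKK2]{DKK2} D. Dolgopyat, V. Kaloshin, L. Koralov, {\it A limit
shape theorem for periodic stochastic dispersion}, Comm. Pure Appl. Math.
{\bf 57} (2004), 1127--1158; arXiv:math/0205033.

\bibitem[Fa]{Fa} K. Falconer, {\it The Hausdorff dimension of self-affine
fractals}, Math. Proc. Cambridge Philos. Soc. {\bf 103} (1988), 339--350.

\bibitem[FT]{FT} C. Freijo, F. Tal, {\it Rotation sets for random
compositions of $\T^2$ homeomorphisms}, arXiv:2510.11989.

\bibitem[HM]{HM} M. Hairer, J. Mattingly, {\it Yet another look at Harris'
ergodic theorem for Markov chains}, Progr. Probab. {\bf 63} (2011), 109--117.

\bibitem[Ho]{Ho} L. H\"ormander, {\it Hypoelliptic second order differential
equations}, Acta Math. {\bf 119} (1967), 147--171.

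\bibitem[KW]{KW} Y. Katznelson, B. Weiss, {\it A simple proof of some
ergodic theorems}, Israel J. Math. {\bf 42} (1982), 291--296.

\bibitem[Ku]{Ku} H. Kunita, {\it Stochastic flows and stochastic
differential equations}, Cambridge University Press, 1990.

\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, {\it Dimension formula for
random transformations}, Comm. Math. Phys. {\bf 117} (1988), 529--548.

\bibitem[Ma]{Ma} P. Mattila, {\it Geometry of sets and measures in Euclidean
spaces}, Cambridge University Press, 1995.

\bibitem[Sch]{Sch} M. Scheutzow, {\it Chaining techniques and their
application to stochastic flows}, in Trends in stochastic analysis,
Cambridge University Press, 2009.

\bibitem[SS]{SS} M. Scheutzow, D. Steinsaltz, {\it Chasing balls through
martingale fields}, Ann. Probab. {\bf 30} (2002), 2046--2080.

\end{thebibliography}
\end{document}
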